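\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\hb}{\hat b}

\title{Optimal Mixing of the Glauber Dynamics for the Hard-Core Model\\ up to and at the Tree Uniqueness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Glauber dynamics for the hard-core model on $n$-vertex graphs of maximum degree $\Delta\ge3$, at fugacities up to the tree uniqueness threshold $\lambda_c(\Delta)$. Efthymiou, Hayes, \v{S}tefankovi\v{c}, Vigoda and Yin (2016) proved $O_\delta(n\log n)$ mixing at $\lambda<(1-\delta)\lambda_c$ for large degree and girth at least $7$. Later work removed both restrictions but left the behavior near the threshold open. At $\lambda_c$ itself, for fixed $\Delta$, the best bounds were $\Omega(n^{3/2})$ and $\widetilde O(n^{2+1/(\Delta-2)})$.

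We prove that on every graph the mixing time is $O(\delta^{-1}n\log n)$ at $\lambda\le(1-\delta)\lambda_c$, and $O(n\sqrt{n/\Delta}+n\log\Delta)$ at $\lambda_c$, with absolute constants. For each fixed $\Delta$ we determine the worst-case mixing time up to a constant factor, uniformly for $\lambda_c/2\le\lambda\le\lambda_c$. At the threshold it is $\Theta(n^{3/2})$.

The proof reveals the occupied vertices at random times. We show that a typical revealed set damps belief propagation enough to halve the worst-case influence bound, and that atypical revealed sets can be paid for.
\end{abstract}

\section{Introduction}

\subsection*{Background}

The hard-core model on a graph $G=(V,E)$ with fugacity $\lambda>0$ is the distribution $\mu$ that gives each independent set $S$ a mass proportional to $\lambda^{|S|}$. The Glauber dynamics samples from $\mu$ by repeatedly picking a uniformly random vertex and resampling its state conditioned on all the others. Its mixing time $\Tmix(\eps)$ is the number of steps after which, from every start, the chain is within total variation distance $\eps$ of $\mu$. We write $\Tmix=\Tmix(1/4)$ and $n=|V|$.

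On graphs of maximum degree $\Delta$, the difficulty of sampling is governed by
\[
\lambda_c=\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^{\Delta},
\]
the uniqueness threshold of the $\Delta$-regular tree \cite{Kelly}. Below it, Weitz \cite{Weitz} gave an efficient counting algorithm for constant $\Delta$. Above it, the dynamics can be exponentially slow \cite{MWW} and approximate counting is hard \cite{Sly}.

Efthymiou, Hayes, \v{S}tefankovi\v{c}, Vigoda and Yin \cite{EHSVY} proved $\Tmix(\eps)\le C(\delta)\,n\log(n/\eps)$ for $\lambda<(1-\delta)\lambda_c$, provided that $\Delta\ge\Delta_0(\delta)$ and the girth is at least $7$. Spectral independence \cite{ALO,CLV20} led to the removal of both restrictions, first for bounded degree \cite{CLV21} and then with a constant $\exp(O(1/\delta))$ that does not depend on $\Delta$ \cite{CFYZ22,CE}.

Attention then moved to the threshold itself. Chen, Chen, Yin and Zhang \cite{CCYZ} proved that $\Tmix$ is polynomial at $\lambda_c$, and Chen and Jiang \cite{CJ} lowered the bound to $\widetilde O(n^{4+4/(\Delta-2)})$. The best results we know of are due to Ju, Liu and Yin \cite{JLY}. They prove the upper bound $\widetilde O(n(n/\Delta)^{1+1/(\Delta-2)})$ and, for fixed $\Delta$, the lower bound $\Omega(n^{3/2})$.

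\subsection*{Main Results}

We close this gap, and find the correct dependence on $\delta$ below the threshold.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $\Delta\ge3$, all graphs on $n\ge\Delta$ vertices with maximum degree at most $\Delta$, all $\delta\in[0,1)$ and all $\lambda\le(1-\delta)\lambda_c(\Delta)$, the Glauber dynamics satisfies
\[
\Tmix\le Cn\left(\log\Delta+\frac1{\delta_*}\log\frac{2\delta_*^2n}{\Delta}\right),
\qquad\text{where }\delta_*=\max\{\delta,\sqrt{\Delta/n}\}.
\]
If $\delta>0$, then also $\Tmix(\eps)\le C\delta^{-1}n\log(n/\eps)$ for all $\eps\in(0,1/2)$.
\end{theorem}

Thus the mixing theorem of \cite{EHSVY} holds with $C(\delta)=O(1/\delta)$, for every degree and every girth. At $\lambda_c$ we get $\Tmix=O(n\sqrt{n/\Delta}+n\log\Delta)$. For fixed $\Delta$, Theorem \ref{thm:main} is tight at every distance from the threshold.

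\begin{theorem}\label{thm:lower}
For all $\Delta\ge3$ there is $c>0$ such that for all $n\ge\Delta$ and all $\delta\in[0,1/2]$, some $n$-vertex graph of maximum degree at most $\Delta$ has, at $\lambda=(1-\delta)\lambda_c(\Delta)$,
\[
\Tmix\ge\frac{cn}{\delta_*}\log\frac{2\delta_*^2n}{\Delta}.
\]
\end{theorem}

The case $\delta=0$ of Theorem \ref{thm:lower} is due to \cite{JLY}, and we deduce the other cases from their covariance bounds. Our upper bounds do not rely on that paper.

Theorem \ref{thm:main} follows from two entropy inequalities. For a distribution $\nu$ on independent sets, let $J_v(\nu)$ be the relative entropy between the laws of the state of $v$ under $\nu$ and under $\mu$, conditioned on all other vertices and averaged over $\nu$. Put $J(\nu)=\sum_vJ_v(\nu)$.

\begin{theorem}\label{thm:entropy}
There is an absolute constant $C$ such that for all $\Delta\ge3$, all graphs of maximum degree at most $\Delta$, and all $\nu$:
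\begin{enumerate}
\item If $\delta>0$ and $\lambda\le(1-\delta)\lambda_c$, then $\KL(\nu\|\mu)\le C\delta^{-1}J(\nu)$.
\item If $\lambda\le\lambda_c$ and $t\in(0,1]$, then $\KL(\nu\|\mu)\le C\left(J(\nu)/t+nt^2/\Delta\right)$.
\end{enumerate}
\end{theorem}

\subsection*{Contributions}

We use the process behind the field dynamics \cite{CFYZ21,CE}, in which each occupied vertex is revealed at rate $1$. At time $s$ the unrevealed vertices form a hard-core model with fugacity $e^{-s}\lambda$. For large $\Delta$, the worst-case bound on its total influence is about $2/(\delta+s)$, and this is sharp \cite{CJ}. The constant $2$ becomes an exponent: using only this bound, one loses a factor of about $\delta^{-2}$. At $\delta=n^{-1/2}$ this matches the quadratic bound of \cite{JLY}.

The worst case occurs when nothing has been revealed. A revealed vertex removes its neighbors from the graph, and a typical revealed set has exactly the density needed to lower the total influence to $1/s$. Proving this on all graphs is our main contribution (Theorem \ref{thm:uniform}). It is a local uniformity property in the spirit of \cite{EHSVY}: either the graph looks locally like the critical tree, where the effect of a revealed vertex can be computed, or influences decay quickly anyway.

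Since $n$ is arbitrary, some regions are always atypical, and $\nu$ may favor them. We therefore follow a test vector along the process and damp it in the atypical regions. Transporting a vector along such a flow is an idea from the multiscale Bakry--\'Emery method \cite{BB,BD} and from \cite{KL}. The damping, and the estimate of its cost, are what give the exponent $1$ with no logarithmic loss.

\subsection*{Outline of Paper}

Section \ref{sec:BP} states the facts we need about belief propagation (BP). Section \ref{sec:reveal} introduces the revealing process, and Section \ref{sec:uniform} states the local uniformity theorem. Section \ref{sec:mixing} proves Theorems \ref{thm:main} and \ref{thm:entropy}. The remaining proofs are in the appendix.

\section{BP Convergence}\label{sec:BP}

All graphs have maximum degree at most $\Delta$, and $d=\Delta-1$. From now on we say that $\lambda$ has \emph{slack} $\delta$ if $\lambda=e^{-\delta}\lambda_c$. A fugacity $\lambda\le(1-\delta)\lambda_c$ has slack at least $\delta$. The letter $C$ denotes absolute constants that may change from line to line, and $\|\cdot\|$ is the Euclidean norm. Let $\sigma_v=\one\{v\in S\}$ and $m_v=\E_\mu\sigma_v$. For $\lambda\le\lambda_c$ we use
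\[
1/\Delta\le\lambda_c\le4/(\Delta-2)\le12/\Delta,
\qquad
\lambda/C\le\lambda(1+\lambda)^{-\Delta-1}\le m_v\le\lambda.
\]

We describe Weitz's tree \cite{Weitz} in a padded form. Attach infinite trees to $G$ to make a $\Delta$-regular graph $\hat G$, and fix an order on its vertices. Let $H$ be an induced subgraph of $G$ and let $v\in V$. The \emph{nodes} of the tree rooted at $v$ are the non-backtracking walks $x=(x_0,\dots,x_k)$ in $\hat G$ with $x_0=v$. We write $|x|=k$, and use $x_i$ both for a vertex and for the ancestor at depth $i$. The root has $\Delta$ children and every other node has $d$.

Put $H_{x_0}=H$. For a child $y$ of $x$, obtain $H_y$ from $H_x$ by deleting $x$ and the children of $x$ that precede $y$. A node $x$ is \emph{alive} if $x_i\in H_{x_i}$ for all $i\le|x|$, and \emph{dead} otherwise. Its \emph{message} $p_x$ is the probability that $x$ is occupied in the hard-core model on $H_x$ if $x$ is alive, and $0$ if $x$ is dead. The message of an alive node is obtained from those of its children by the BP map
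\[
F_\lambda(p_1,p_2,\dots)=\frac{\lambda\prod_i(1-p_i)}{1+\lambda\prod_i(1-p_i)}.
\]
With $d$ arguments and $\lambda=\lambda_c$, the fixed point is $1/d$. The corresponding marginal at the root is $1/\Delta$.

The \emph{walk from a node} moves to a uniformly random child at each step. Let $P_k(v,w)$ be the probability that the walk from the root $v$ is at the vertex $w$ after $k$ steps. The matrix $P_k$ is symmetric and stochastic on $\hat G$.

The following five lemmas are proved in Appendix \ref{app:BP}. The first sharpens an inequality from \cite{CJ}. The second uses the potential of \cite{LLY,EHSVY}, which in our variables is $\psi(p)=2\sqrt d\,\mathrm{artanh}\sqrt p$.

\begin{lemma}\label{lem:Q}
Let $\lambda$ have slack $\delta\ge0$, let $p=F_\lambda(p_1,\dots,p_d)$ with all $p_i\in[0,1)$, and let $Q=dp\sum_ip_i$. Then
\[
Q\le1-\delta(d-1)p-(dp-1)^2/9 .
\]
In particular $Q\le1-(1-1/d)\delta+3\delta^2$, and $Q\le1-\delta/144$ if $\delta\le4$.
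\end{lemma}

\begin{lemma}\label{lem:contract}
Let $\lambda\le\lambda_c$, $|\theta|\le1$ and $\eta\in(0,1]$. Let $p,p'\in[0,\frac{e\lambda_c}{1+e\lambda_c}]^d$, and let $\bar\xi$ be the root mean square of the $d$ numbers $\psi(p_i)-\psi(p_i')$. Then
\[
|\psi(F_\lambda(p))-\psi(F_{e^\theta\lambda}(p'))|\le(1-\eta/2)\bar\xi+C\eta^{3/2}+C|\theta|.
\]
\end{lemma}

\begin{lemma}\label{lem:fixed}
Let the slack be $\delta\in[0,1]$, let $x$ be a non-root node and let $k\ge1$. Let $\pi$ be the probability that the walk from $x$ is at a dead node after $k$ steps. Then $(dp_x-1)^2\le C(\pi+k^{-1/2}+\delta^2k)$.
\end{lemma}

Define the influence matrix $\Psi(v,w)=\Cov_\mu(\sigma_v,\sigma_w)/m_v$, and give a node $x$ of the tree rooted at $v$ the weight $W(x)=(1-m_v)\prod_{i=1}^{|x|}p_{x_i}$. The expansion of influences over the tree comes from \cite{ALO,CLV20}. Its comparison with the uniform walk follows \cite{SSSY}.

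\begin{lemma}\label{lem:influence}
We have $|\Psi(v,w)|\le\sum_{x\text{ ending at }w}W(x)$. If the slack is $\delta\in(0,4]$, then for all $k\ge1$ and every function $g\ge0$ on nodes,
\begin{equation}\label{eq:CS}
\sum_{|x|=k}W(x)g(x)\le\omega_k\left(\E\left[g(x_k)^2\one\{x_k\text{ alive}\}\right]\right)^{1/2},
\qquad\omega_k=12(1-\delta/144)^{(k-1)/2},
\end{equation}
where $x_k$ is the position of the walk from the root. Hence there are an absolute constant $C_0\ge1$ and a convex combination $K_\delta$ of the $P_k$, with coefficients depending only on $\delta$, such that
\begin{equation}\label{eq:dom}
\sum_w|\Psi(v,w)\theta_w|\le\frac{C_0}{\delta}\sqrt{(K_\delta\theta^2)(v)}\qquad\text{for all }\theta .
\end{equation}
In particular, the operator norms of $|\Psi|$ on $\ell^2$ and on $\ell^\infty$ are at most $C_0/\delta$.
\end{lemma}

The last lemma bounds the response to an external field. A response bound of this kind is also the basis of the critical covariance estimate in \cite{JLY}.

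\begin{lemma}\label{lem:response}
There is an absolute constant $C_1\ge12$ such that for $\lambda\le\lambda_c$, $\eta\in(0,1]$ and $\theta\in[-1,1]^V$,
\[
\log\E_\mu e^{\langle\theta,\sigma-m\rangle}\le\frac{C_1}{\Delta}\left(\frac{\|\theta\|^2}{\eta}+n\eta^2\right).
\]
\end{lemma}

\section{The Revealing Process}\label{sec:reveal}

By continuity it suffices to prove Theorem \ref{thm:entropy} when $\nu$ has full support, and we assume this. Put
\[
I_v=\sum_{S\ni v}\left(\sqrt{\nu(S)}-\sqrt{\lambda\nu(S-v)}\right)^2,\qquad I=I(\nu)=\sum_vI_v .
\]
The quantity $I/(1+\lambda)$ is the sum over $v$ of the expected conditional variances of $\sqrt{\nu/\mu}$. The entropy of a function is at least the variance of its square root, so $I\le5J$. For every $g$ with values in $[0,1]$, the inequality $(a+b)^2\le2a^2+2b^2$ gives
\begin{equation}\label{eq:insert}
\E_\nu[\sigma_v\,g(S-v)]\le2\lambda\,\E_\nu g+2I_v .
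\end{equation}

Let $q_v=\E_\nu\sigma_v$. We compare the marginals of $\nu$ and $\mu$ through
\[
b_v=q_v-m_v,\qquad\hb_v=\min\{q_v,2\lambda\}-m_v .
\]
By \eqref{eq:insert},
\begin{equation}\label{eq:trunc}
|\hb_v|\le2\lambda,\qquad0\le b_v-\hb_v\le2I_v,\qquad\langle\hb,b\rangle\ge\|\hb\|^2 .
\end{equation}

Now draw $S\sim\nu$ and reveal each vertex of $S$ at an independent exponential time of mean $1$. Let $T_s$ be the set revealed by time $s$, and let $\FF_s$ be the filtration of this process. Put $G_s=G-N[T_s]$, where $N[\cdot]$ is the closed neighborhood, and $\lambda_s=e^{-s}\lambda$. Let $\nu_s$ be the law of $S\setminus T_s$ given $\FF_s$. If $\nu=\mu$, this law is the hard-core model $\mu_s$ on $G_s$ with fugacity $\lambda_s$.

We write $m(s)$, $q(s)$, $b(s)$, $\hb(s)$ and $\Psi_s$ for the quantities above computed from $\nu_s$ and $\mu_s$, extended by zero outside $G_s$. A vertex $w$ is revealed at rate $q_w(s)$. Given $\FF_s$, the future is the revealing process for $(G_s,\lambda_s,\nu_s)$.

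\begin{lemma}\label{lem:process}
For $\lambda\le\lambda_c$ the following hold.
\begin{enumerate}
\item $\E I(\nu_s)=e^{-s}I(\nu)$ and $\E\,\KL(\nu_s\|\mu_s)\le\KL(\nu\|\mu)$.
\item The processes $e^sq(s)$ and $b(s)+\int_0^s\Psi_u^{\mathsf T}b(u)\,du$ are martingales.
\item $\KL(\nu\|\mu)\le C\int_0^\infty\lambda_s^{-1}\,\E\|\hb(s)\|^2\,ds+CJ(\nu)$.
\end{enumerate}
\end{lemma}

Part 3 reduces our task to an estimate on marginals. Let $h(\delta)$ be the smallest number such that
\[
\|\hb\|\le h(\delta)\sqrt{\lambda I(\nu)}
\]
for all graphs and all $\nu$, at slack $\delta$. Part 2 lets us test $b$ against a moving vector. If $\theta(s)$ is adapted and $\frac{d\theta}{ds}=\Psi_s\theta-\varrho(s)$ with $\varrho$ bounded, then
\begin{equation}\label{eq:dual}
\langle\theta(0),b(0)\rangle=\E\langle\theta(t),b(t)\rangle+\int_0^t\E\langle\varrho(s),b(s)\rangle\,ds .
\end{equation}
Taking $\varrho=0$ gives a first estimate.

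\begin{lemma}\label{lem:apriori}
We have $h(\delta)\le C$ for $\delta\ge4$, and $h(\delta)\le C\delta^{-C_0}$ for $0<\delta\le4$.
\end{lemma}

Lemmas \ref{lem:process} and \ref{lem:apriori} are proved in Appendix \ref{app:process}. In Section \ref{sec:mixing} we obtain the sharp exponent.

\begin{theorem}\label{thm:h}
For all $\delta>0$ we have $h(\delta)\le C(1+1/\delta)$.
\end{theorem}

\section{Local Uniformity for the Revealed Set}\label{sec:uniform}

The next theorem says that the influence matrix at time $s$ is at most $(1+o(1))/s$ outside a bad set. A vertex is bad with small probability, unless $\nu$ has a large Dirichlet form $I$ nearby.

\begin{theorem}\label{thm:uniform}
There are absolute constants $\gamma,s_1\in(0,1)$ such that for all $s\in(0,s_1]$, all slacks $\delta\in[0,3s]$, all $G$ and all $\nu$, there are a set $B\subseteq V$ determined by $T_s$ and numbers $\beta_v\ge0$ with the following properties.
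\begin{enumerate}
\item $\Prob[v\in B]\le s^\gamma+\beta_v$ for all $v$, and $\sum_v\beta_v\le\Delta I(\nu)/s$.
\item For all $\theta\in\mathbb R^V$,
\[
\langle\theta,\Psi_s\theta\rangle\le\frac{1+s^\gamma}{s}\|\theta\|^2+\frac{2C_0}{s}\|\theta\|\,\|\theta\one_B\|.
\]
\end{enumerate}
\end{theorem}

The proof is in Appendix \ref{app:uniform}. Here is where the constant $1$ comes from. On the critical tree the nodes at each positive depth have total weight $1$. By Lemma \ref{lem:Q}, lowering the fugacity by the factor $e^{-s}$ makes this weight decay at rate $s(d-1)/(2d)$ per level. Each vertex is revealed with probability about $s/\Delta$, and then its parent dies. We compute that this adds $s(d+1)/(2d)$ to the rate. The total rate is $s$, so the weights sum to $1/s$.

On a general graph, a walk that survives for $1/s$ steps rarely passes near a short cycle or a vertex of low degree. The marginals around it are therefore close to $1/\Delta$. Its neighborhood is also large enough for the number of revealed vertices there to concentrate.

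\section{Proof of Rapid Mixing}\label{sec:mixing}

\begin{proof}[Proof of Theorem \ref{thm:h}]
Put $c=\gamma/(4C_0+8)$, and let $s_0\le s_1$ be a small absolute constant with $s_0^c\le1/2$. Until the last paragraph of the proof, $C$ does not depend on $s_0$ or on the constant $A$ introduced below. Lemma \ref{lem:apriori} covers $\delta\ge s_0$, so let the slack be $\delta<s_0$.

\emph{The test vector.}
For $s\in[\delta,s_0]$ put $s'=s^{1+c}$. Condition on $\FF_{s'}$ and apply Theorem \ref{thm:uniform} to $(G_{s'},\lambda_{s'},\nu_{s'})$ with duration $s-s'$. This is allowed because $\delta+s'\le3(s-s')$. Call the resulting set $B_s$.

Let $A\ge2^{C_0+1}$ be a large constant, put $M_s=A\lambda s/\delta^2$, and let $[\theta]_s$ be the vector $\theta$ with its entries clipped to $[-M_s,M_s]$. Start from $\theta(0)=\hb(0)$ and solve $\frac{d\theta}{ds}=\Psi_s\theta-\varrho$. Here $\varrho=0$ for $s<\delta$, and
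\[
\varrho=s^{-1-2c}\,\theta\one_{B_s}+\frac{2C_0}{s}\left(\theta-[\theta]_s\right)\qquad\text{for }s\in[\delta,s_0].
\]
The right side is Lipschitz in $\theta$, and $\varrho_v\theta_v\ge0$ for every $v$. Write $N=\|\theta(0)\|$.

On $[0,\delta]$ the $\ell^2$ and $\ell^\infty$ norms of $\theta$ grow by a factor of at most $2^{C_0}$, by Lemma \ref{lem:influence}. For $s\ge\delta$, Theorem \ref{thm:uniform} and the AM--GM inequality give $\langle\theta,\Psi_s\theta-\varrho\rangle\le(1+Cs^c)\|\theta\|^2/s$. Since $s^{c-1}$ is integrable,
\begin{equation}\label{eq:growth}
\|\theta(u)\|\le CNs/\delta\qquad\text{for all }u\le s,\ s\in[\delta,s_0].
\end{equation}
Also $\|\theta(s)\|_\infty\le2M_s$ on $[\delta,s_0]$. This holds at $s=\delta$. If a largest entry has absolute value at least $2M_s$, then the clipping term outweighs $\Psi_s\theta$ at that entry, so the bound persists.

By \eqref{eq:trunc} and \eqref{eq:dual}, $N^2$ is at most the sum of a terminal term, a clipping term and a bad-set term. We bound each of them, using $\sum_v(b_v(s)-\hb_v(s))\le2I(\nu_s)$ and $\E I(\nu_s)\le I$.

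\emph{The terminal term.} By \eqref{eq:growth},
\[
\E\langle\theta(s_0),b(s_0)\rangle\le Ch(\delta+s_0)\,N\sqrt{\lambda I}/\delta+CA\lambda I/\delta^2 .
\]

\emph{The clipping term.} We have $(|\theta_v|-M_s)_+\le\min\{\theta_v^2/M_s,M_s\}$. The integrand is therefore at most
\[
\frac{2C_0}{s}\left(\frac{2\lambda\,\E\|\theta(s)\|^2}{M_s}+2M_sI\right)\le\frac{CN^2}{A}+\frac{CA\lambda I}{\delta^2}.
\]

\emph{The bad-set term.} The part $b-\hb$ contributes at most $4s^{-1-2c}M_sI$ to the integrand, and this integrates to at most $CA\lambda I/\delta^2$.

For the part $\hb$ we dominate $\theta(s)$ by a vector that is known at time $s'$. By \eqref{eq:dom},
\[
\frac{d}{du}\theta_v^2\le\frac{C_0}{u}\left(\theta_v^2+(K_{\delta+u}\theta^2)(v)\right).
\]
The matrix $K_{\delta+u}$ is deterministic, nonnegative and doubly stochastic. Compare with the solution of the corresponding linear equation on $[s',s]$. This gives an $\FF_{s'}$-measurable vector $\Theta$ with $|\theta_v(s)|\le\Theta_v$ and
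\[
\|\Theta\|\le(s/s')^{C_0}\|\theta(s')\|\le CNs^{1-C_0c}/\delta .
\]
By Cauchy--Schwarz and part 1 of Theorem \ref{thm:uniform},
\[
\sum_v\E\left[\one\{v\in B_s\}|\hb_v(s)|\;\middle|\;\FF_{s'}\right]^2\le s^\gamma\,\E\left[\|\hb(s)\|^2\;\middle|\;\FF_{s'}\right]+8\lambda^2\Delta I(\nu_{s'})/s .
\]
Since $\lambda\Delta\le12$ and $(C_0+2)c=\gamma/4$, we obtain
\[
s^{-1-2c}\,\E\sum_{v\in B_s}|\theta_v(s)\hb_v(s)|\le\frac{CN\sqrt{\lambda I}}{\delta}\left(s^{\gamma/4}h(\delta+s)+s^{-3/4}\right).
\]

\emph{Conclusion.} Fix $\delta_0\in(0,s_0)$ and let $g=\sup_{\delta_0\le u\le4}uh(u)$, which is finite by Lemma \ref{lem:apriori}. For $\delta\ge\delta_0$ we have $h(\delta+s)\le g/s$. Fix $A$ so that the clipping term contributes at most $N^2/2$ besides its multiple of $\lambda I/\delta^2$. Then $X=\delta N/\sqrt{\lambda I}$ satisfies
\[
X^2\le C\left(s_0^{-C_0}+s_0^{\gamma/4}g\right)X+CA .
\]
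Now fix $s_0$ so that $Cs_0^{\gamma/4}\le1/2$. Then $X\le C'+g/2$ for an absolute constant $C'$. Taking the supremum over graphs, $\nu$ and $\delta\in[\delta_0,4]$ gives $g\le C''+g/2$. So $g$ is bounded independently of $\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let the slack be $\delta$. By Theorem \ref{thm:h} and part 1 of Lemma \ref{lem:process}, for all $t\ge0$ with $\delta+t>0$,
\begin{equation}\label{eq:tail}
\int_t^\infty\lambda_s^{-1}\E\|\hb(s)\|^2ds\le I\int_t^\infty h(\delta+s)^2e^{-s}ds\le C\left(1+\frac1{\delta+t}\right)J .
\end{equation}
With $t=0$, part 3 of Lemma \ref{lem:process} gives the first claim.

For the second claim we may assume that $\delta\le4$ and that $t$ is below a small absolute constant. Apply the entropy inequality $\langle\theta,b\rangle\le\KL(\nu\|\mu)+\log\E_\mu e^{\langle\theta,\sigma-m\rangle}$ with $\theta=\eta\Delta\hb/(2C_1)\in[-1,1]^V$. Lemma \ref{lem:response} gives
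\[
\Delta\|\hb\|^2\le C\left(\KL(\nu\|\mu)/\eta+n\eta/\Delta\right).
\]
Use this for $(\nu_s,\mu_s)$ with $s\le t$, where $\lambda_s^{-1}\le C\Delta$. The interval $[0,t]$ then contributes at most $Ct(\KL(\nu\|\mu)/\eta+n\eta/\Delta)$ to the bound in part 3 of Lemma \ref{lem:process}. Choose $\eta=2Ct$, absorb $\KL(\nu\|\mu)/2$ into the left side, and add \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the slack exceeds $4$, then $\lambda\Delta\le1/4$, and path coupling gives $\Tmix(\eps)\le Cn\log(n/\eps)$. This implies both claims.

Otherwise let $k_j$ be the relative entropy of the chain after $j$ steps. Every independent set has mass at least $(C\Delta)^{-n}$, so $k_0\le Cn\log\Delta$. By convexity and the chain rule, a step from the law $\nu$ lowers the relative entropy by at least $J(\nu)/n$. The first part of Theorem \ref{thm:entropy} thus gives
\begin{equation}\label{eq:decay}
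k_{j+1}\le\left(1-\frac{\delta}{Cn}\right)k_j .
\end{equation}
With Pinsker's inequality, this proves the bound on $\Tmix(\eps)$.

Next apply the second part with $t=\min\{1,\sqrt{k_j\Delta/(2Cn)}\}$. It shows that the relative entropy falls from $2x$ to $x$ within $Cn\max\{1,\sqrt{n/(\Delta x)}\}$ steps. So it reaches $n/\Delta$ within $Cn\log\Delta$ steps. Summing a geometric series, it reaches $\delta_*^2n/(8\Delta)$ within $Cn/\delta_*$ further steps. If $\delta_*=\sqrt{\Delta/n}$, this value is $1/8$. Otherwise $\delta_*=\delta$, and by \eqref{eq:decay} we reach $1/8$ after $C\delta^{-1}n\log(2\delta^2n/\Delta)$ more steps. At that point the total variation distance is at most $1/4$.
\end{proof}

\section{Conclusions}

For every fixed degree, Theorems \ref{thm:main} and \ref{thm:lower} give the order of the worst-case mixing time as the fugacity rises to the threshold, including at the threshold itself. The upper bound is uniform in $\Delta$, but we have not proved a matching lower bound when $\Delta$ grows with $n$. We have also made no attempt to keep the absolute constants small.

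The argument needs a localization process that preserves the model, and a local computation of the damping caused by one typical observation. It would be interesting to carry this out for the Ising model and for other antiferromagnetic two-spin systems.

\appendix

\section{BP Convergence: Missing Proofs in Section \ref{sec:BP}}\label{app:BP}

\begin{proof}[Proof of Lemma \ref{lem:Q}]
Let $y=(d-1)p/(1-p)\le4$ and $\bar p=\sum_ip_i/d$. Since $\lambda_c(1-1/d)^d=1/(d-1)$, the AM--GM inequality gives
\[
ye^\delta\le\left(\frac{1-\bar p}{1-1/d}\right)^d\le\exp\left(\frac{d(1-d\bar p)}{d-1}\right).
\]
Hence $d^2\bar p-1\le(d-1)(1-\log y-\delta)$, and
\[
1-Q=(1-p)\left(1-\frac{y(d^2\bar p-1)}{d-1}\right)\ge(1-p)\left(1-y+y\log y+\delta y\right).
\]
Now use $1-y+y\log y\ge(\sqrt y-1)^2\ge(y-1)^2/9$, together with $(1-p)(y-1)=dp-1$ and $(1-p)y=(d-1)p$. The first consequence follows by maximizing over $p$. For the second, treat $dp\ge1/2$ and $dp<1/2$ separately.
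\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:contract}]
On the given range $\psi$ is bounded, and $|\psi(p)-\psi(p')|$ is comparable to $|\sqrt{dp}-\sqrt{dp'}|$. The derivative of $\psi(F_\lambda)$ in $\log\lambda$ is $\sqrt{dF_\lambda}\le C$, so we may assume $\theta=0$. The derivative of $\psi(F_\lambda)$ in $\psi(p_i)$ is $-\sqrt{F_\lambda\,p_i}$.

Move from $p$ to $p'$ in unit time, linearly in the coordinates $\psi(p_i)$, and let $z(t)$ be the value of $\psi(F_\lambda)-\psi(1/d)$. By Cauchy--Schwarz and Lemma \ref{lem:Q},
\[
|z'|\le\sqrt Q\,\bar\xi\le\bar\xi/(1+z^2/C).
\]
Integrating, $\xi=|z(1)-z(0)|$ satisfies $\xi+\xi^3/C\le\bar\xi$. Finally $\xi^3/C\ge\eta\xi-C'\eta^{3/2}$, and $1/(1+\eta)\le1-\eta/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fixed}]
Let $\xi_x=|\psi(p_x)-\psi(1/d)|\le C$. Compare with the fixed point at $\lambda_c$ in Lemma \ref{lem:contract}, and square. For alive $x$ this gives $\xi_x^2\le(1-\eta/2)\bar\xi_x^2+C\eta^2+C\delta^2/\eta$, where $\bar\xi_x^2$ is the mean of $\xi_y^2$ over the children. Iterate for $k$ steps, stopping at dead nodes. We get $\xi_x^2\le C(e^{-\eta k/2}+\pi+\eta+\delta^2/\eta^2)$. Take $\eta=k^{-1/2}$.
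\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:influence}]
Give each vertex its own fugacity, and let $L_x$ be the derivative of $\log(p_x/(1-p_x))$ with respect to the logarithm of the fugacity of $w$. For alive $x$, the BP map gives $L_x=\one\{x\text{ ends at }w\}-\sum_yp_yL_y$. At the root, $(1-m_v)L_{x_0}=\Psi(v,w)$. Unrolling the recursion proves the first claim.

The walk visits a given node at depth $k$ with probability $1/(\Delta d^{k-1})$. By Lemma \ref{lem:Q}, summing over $x_k,\dots,x_2$ in turn,
\[
\sum_{|x|=k}\Delta d^{k-1}W(x)^2\le\Delta\lambda\sum_{|x|=k}p_{x_1}\prod_{i=1}^{k-1}dp_{x_i}p_{x_{i+1}}\le(\Delta\lambda)^2(1-\delta/144)^{k-1}.
\]
Cauchy--Schwarz gives \eqref{eq:CS}. Since $1+\sum_k\omega_k\le C_0/\delta$, Jensen's inequality gives \eqref{eq:dom}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:response}]
Let $m^\theta$ and $p^\theta$ be the marginals and messages when $v$ has fugacity $e^{\theta_v}\lambda$. Let $\xi_k(v)$ be the root mean square of $\psi(p_x)-\psi(p^\theta_x)$ over the nodes at depth $k$ of the tree rooted at $v$. It vanishes for $k\ge n$. By Lemma \ref{lem:contract} and Minkowski's inequality, for $k\ge1$,
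\[
\xi_k(v)\le(1-\eta/2)\xi_{k+1}(v)+C\eta^{3/2}+C\sqrt{(P_k\theta^2)(v)}.
\]
Take the $\ell^2$ norm over $v\in V$ and iterate. This gives $\|\xi_1\|\le C(\sqrt{n\eta}+\|\theta\|/\eta)$. At the root, $\Delta|m^\theta_v-m_v|\le C(|\theta_v|+\xi_1(v))$. Therefore
\[
\log\E_\mu e^{\langle\theta,\sigma-m\rangle}=\int_0^1\langle\theta,m^{t\theta}-m\rangle\,dt\le\frac C\Delta\left(\|\theta\|\sqrt{n\eta}+\frac{\|\theta\|^2}{\eta}\right),
\]
and the AM--GM inequality finishes the proof.
\end{proof}

\section{The Revealing Process: Missing Proofs in Section \ref{sec:reveal}}\label{app:process}

\begin{proof}[Proof of Lemma \ref{lem:process}]
\emph{Part 1.} On the event $T_s=T$ we have
\[
\nu_s(U)=\nu(T\cup U)(1-e^{-s})^{|T|}e^{-s|U|}/\Prob[T_s=T].
\]
Substitute this into $I_v(\nu_s)$ and average over $T$. Each term of $I_v(\nu)$ is multiplied by the probability $e^{-s}$ that $v$ is not yet revealed. The second statement is the chain rule for relative entropy.

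\emph{Part 2.} The process $e^s\one\{v\in S\setminus T_s\}$ is a martingale in the filtration that also knows $S$. Projecting onto $\FF_s$ shows that $e^sq_v(s)$ is a martingale, so $q_v$ has drift $-q_v$. In the same way, $m_v$ would have drift $-m_v$ if each $w$ were revealed at rate $m_w$. Revealing $w$ changes $m_v$ by $\Psi_s(w,v)-\one\{v=w\}$, and the true rate is $m_w+b_w$. So the drift of $m_v$ is $-m_v+(\Psi_s^{\mathsf T}b)_v-b_v$, and that of $b_v$ is $-(\Psi_s^{\mathsf T}b)_v$.

\emph{Part 3.} Let $D(q,m)=q\log(q/m)-q+m$. The path $(T_s)$ determines $S$, and its law given $S$ does not depend on $\nu$. The formula for the relative entropy of two jump processes gives
\begin{equation}\label{eq:jump}
\KL(\nu\|\mu)=\int_0^\infty\sum_v\E\,D(q_v(s),m_v(s))\,ds .
\end{equation}
Let $D_+(q,\lambda)=D(q,\lambda)\one\{q>\lambda\}$, which is convex in $q$. For $v\in G_s$ we have $\lambda_s/C\le m_v\le\lambda_s$. Treating $q_v\le2\lambda_s$ and $q_v>2\lambda_s$ separately, we get
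\[
D(q_v,m_v)\le C\hb_v^2/\lambda_s+CD_+(q_v,\lambda_s).
\]
Let $\tilde q(s)$ and $\tilde m(s)$ be the rates at which $v$ is revealed, under $\nu$ and under $\mu$, when $S-v$ is also known. Then $q_v(s)=\E[\tilde q(s)\mid\FF_s]$ and $\tilde m(s)\le\lambda_s$. Hence $\E D_+(q_v(s),\lambda_s)\le\E D(\tilde q(s),\tilde m(s))$. By \eqref{eq:jump} for a single vertex, the right side integrates to $J_v(\nu)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
Let $\delta\ge4$, so that $\lambda\Delta\le1/4$. Let $\mathcal L$ be the generator in which occupied vertices leave at rate $1$ and unblocked vertices enter at rate $\lambda$. Solve $-\mathcal Lf=\sigma_v-m_v$, and let $a_x=\max_{S\ni x}|f(S)-f(S-x)|$. Subtract the equations at a maximizing pair $S$, $S-x$. This gives Dobrushin's bound $a_x\le\one\{x=v\}+\lambda\sum_{y\sim x}a_y$. So $a_x\le R(v,x)$, where $R=\sum_k(\lambda A_G)^k$ and $A_G$ is the adjacency matrix. The matrix $R$ is symmetric with row sums at most $4/3$. By reversibility,
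\[
|b_v|\le\sum_xR(v,x)\sum_{S\ni x}|\nu(S)-\lambda\nu(S-x)| .
\]
By Cauchy--Schwarz and \eqref{eq:insert}, the inner sum is at most $\sqrt{2(q_x+\lambda)I_x}\le3\sqrt{\lambda I_x}+2I_x$. Since $|\hb_v|\le\min\{|b_v|,2\lambda\}$,
\[
\hb_v^2\le C\Big(\sum_xR(v,x)\sqrt{\lambda I_x}\Big)^2+C\lambda\sum_xR(v,x)I_x .
\]
Summing over $v$ gives $\|\hb\|^2\le C\lambda I$.

For $\delta<4$, use \eqref{eq:dual} with $\theta(0)=\hb$, $\varrho=0$ and $t=4-\delta$. By Lemma \ref{lem:influence}, the $\ell^2$ and $\ell^\infty$ norms of $\theta$ grow by a factor of at most $(4/\delta)^{C_0}$. With \eqref{eq:trunc} we get $\|\hb\|^2\le(4/\delta)^{C_0}(C\|\hb\|\sqrt{\lambda I}+4\lambda I)$, which proves the claim.
\end{proof}

\section{Local Uniformity: Proof of Theorem \ref{thm:uniform}}\label{app:uniform}

Write $T=T_s$ and $H=G_s$. The model on $H$ has slack in $[s,4s]$. Let $\eps=s^{1/(400C_0)}$, and take $s_1$ so small that $\eps$ is below any absolute constant we need. There are two cases.
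\begin{itemize}
\item \emph{Large degree:} $d\ge1/\eps$. Put $r=0$.
\item \emph{Small degree:} $d<1/\eps$. Let $r$ be the least integer with $d^{-r}\le\eps^{10}$.
\end{itemize}
In both cases put
\[
\kappa=d^{-r},\qquad\eta=\kappa^{12}\eps^2,\qquad\ell=\lceil\kappa^{-17}\eps^{-3}\rceil,\qquad\ell_1=\lceil\eps^{-2}\rceil+1 .
\]
Then $\kappa>\eps^{11}$, $d^{-r-1}\le\eps$, $\ell/\eta\le\eps^{-325}$ and $s\le\eps^{400}$. The order on $V$ that defines the trees is now uniformly random, independent of everything else.

\subsection{Faulty steps and generic vertices}

The notions in this subsection apply to any induced subgraph $H'$ of $G$. Step $j$ of a non-backtracking walk is \emph{faulty} if $x_j\notin H'$, or if $x_j$ is equal or adjacent to one of $x_0,\dots,x_{j-2}$. A step from an alive node that is not faulty leads to an alive node.

Let $\pi_j(x)$ be the probability that the walk from the node $x$ makes a faulty step within $j$ steps, and write $\pi=\pi_\ell$. For a vertex $w$, let $\phi(w)$ be the probability that the $\ell_1$-step walk from the root $w$ is not an induced path in $H'$. Neither quantity depends on the order. We call $x$ \emph{regular} if $\pi(x)\le\eta$, and $w$ \emph{generic} if $\phi(w)\le5\eps$.

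Suppose the slack is at most $\eps^2$. Apply Lemma \ref{lem:fixed} to the children $y$ of the root $w$ and average. This gives
\begin{equation}\label{eq:generic}
(\Delta m_w-1)^2+\Big(\sum_yp_y-\Delta/d\Big)^2\le C(\phi(w)+\eps).
\end{equation}

\begin{lemma}\label{lem:faults}
Averaging over the order and over the walk from any root,
\[
\sum_{i=1}^k\E\left[\pi(x_i)\one\{x_i\text{ alive}\}\right]\le\ell\,(2+\log(k+\ell)).
\]
\end{lemma}

\begin{proof}
Consider the first faulty step after $x_i$. The left side is at most
\[
\ell\sum_{j\le k+\ell}\Prob[x_{j-1}\text{ is alive and step }j\text{ is faulty}].
\]
Condition on the walk. The first step that leaves $H'$ or repeats a vertex contributes at most $1$, and later steps contribute nothing. Each earlier faulty step $j$ has $x_j$ adjacent to some $x_i$ with $i\le j-2$, and the walk survives it only if $x_j$ comes after $x_{i+1}$ in the order.

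For $t$ such steps, these constraints form a forest with $t$ edges. They force the root of each component to come first in that component, which has probability at most $1/(t+1)$. So these steps contribute at most $\sum_{t<k+\ell}1/(t+1)$.
\end{proof}

\begin{lemma}\label{lem:reroot}
Let $x$ be an alive non-root node, and let $w$ be a descendant $t\ge0$ levels below it. Then the vertex $w$ satisfies $\phi(w)\le d^{-t-1}+4d^{2t}\pi_{\ell_1+2t}(x)$.
\end{lemma}

\begin{proof}
We may assume that the line from $x$ to $w$ has no faulty step, since otherwise the bound exceeds $1$. The walk from the root $w$ climbs the whole line and continues to the parent of $x$ with probability at most $d^{-t-1}$. Otherwise it climbs $j\le t$ steps to a node $u$ and leaves the line through a child of $u$. It follows any given continuation with probability at most $d^{-j}$ times the probability for the walk from the node $u$.

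If the resulting walk is not an induced path in $H'$, there are two possibilities. The continuation may have a faulty step as a walk from $u$. If it has none, it reaches a neighbor of a line vertex strictly below $u$. From the first such position, stepping onto the line and climbing to $u$ produces a faulty step within $t$ further steps.

For the walk from $u$, these events have total probability at most $(1+d^t)\pi_{\ell_1+t}(u)\le2d^{2t}\pi_{\ell_1+2t}(x)$. Sum over $j$.
\end{proof}

\subsection{The rate at which generic vertices are revealed}

Let $u_1=\eps^3$. For vertices of $\hat G$, with $I_z$ and $\hb_z$ equal to zero outside $G$, define
\[
\tilde I_y=\sum_{z\in N[y]}I_z,\qquad\zeta_w=\Delta^2\,\E\,\hb_w(u_1)^2+\sum_{j=0}^{\ell_1}(P_j\tilde I)(w).
\]
By Lemma \ref{lem:apriori},
\begin{equation}\label{eq:zeta}
\sum_w\zeta_w\le C\Delta\eps^{-6C_0}I .
\end{equation}

\begin{lemma}\label{lem:rate}
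If $w$ is generic in $G$ and $u\le s$, then $\E(1-\Delta q_w(u))_+\le C(\sqrt\eps+\zeta_w/\sqrt\eps)$.
\end{lemma}

\begin{proof}
The process $q_w$ is a supermartingale, and $q_w\ge m_w+\hb_w$. So the left side is at most $\E|1-\Delta m_w(u_1)|+\sqrt{\zeta_w}$. By \eqref{eq:insert}, a vertex $y$ lies in $N[T_{u_1}]$ with probability at most $u_1(C+2\tilde I_y)$. Hence the expectation of $\phi(w)$ in $G_{u_1}$ is at most $C\eps+\zeta_w$. By \eqref{eq:generic}, the left side is at most $C\sqrt{\eps+\zeta_w}$.
\end{proof}

\subsection{Reduction to a damping estimate}

In the tree of $H$, let $A(z,x)$ be the product of $\sqrt{p_yp_{y'}}$ over the edges $yy'$ on the line from a non-root node $z$ to its descendant $x$. Then
\begin{equation}\label{eq:WA}
W(x)=(1-m_v)\sqrt{p_{x_1}p_x}\,A(x_1,x).
\end{equation}
Put $\chi=s(d-1)/(2d)-24s^2$. If a fraction $f$ of the children of $z$ is dead, then Cauchy--Schwarz and Lemma \ref{lem:Q} give
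\begin{equation}\label{eq:step}
\sum_{y\text{ child of }z}A(z,y)\le\sqrt{(1-f)Q}\le e^{-\chi-f/2}.
\end{equation}
The next lemma supplies the extra damping caused by the revealed vertices.

\begin{lemma}\label{lem:damping}
There is a function $\Gamma\ge0$ on the alive nodes of the trees of $H$ such that, for every root $v$ and every $k\ge1$, the following hold.
\begin{enumerate}
\item For each child $x_1$ of the root, $\sum_xA(x_1,x)\,e^{\Gamma(x)+\chi(k-1)}\le1$. The sum is over the alive descendants of $x_1$ with $|x|=k$.
\item Let $\mathrm{def}(x)=\left(|x|s\frac{d+1}{2d}-\Gamma(x)\right)_+$ for alive $x$, and $\mathrm{def}(x)=0$ for dead $x$. Averaging over $T$, the order and the walk,
\[
\E\,\mathrm{def}(x_k)\le C\sqrt\eps\,(1+ks)+\frac{Cs}{\sqrt\eps}\sum_{j\le k+1}(P_j\zeta)(v).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Call an alive node $x$ at depth $k>r$ \emph{good} if $x_{k-r}$ is regular in $H$ and $\mathrm{def}(x)\le\eps^{1/4}$. By Lemma \ref{lem:reroot}, a good node ends at a vertex that is generic in $H$. By Lemma \ref{lem:fixed}, it has $dp_x\le1+C\sqrt\eps$.

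Suppose the root $v$ is generic in $H$. By \eqref{eq:generic} and Cauchy--Schwarz, $(1-m_v)\sum_{x_1}\sqrt{p_{x_1}/d}\le1+C\sqrt\eps$. So \eqref{eq:WA} and part 1 of Lemma \ref{lem:damping} give
\begin{equation}\label{eq:good}
\sum_{x\text{ good}}W(x)\le(1+C\eps^{1/4})\sum_{k\ge1}e^{-ks(d+1)/(2d)-\chi(k-1)}\le\frac{1+C\eps^{1/4}}{s}.
\end{equation}

For any root $v$, with $\omega_k$ taken at slack $s$, define
\[
Y_v=s\sum_{k\ge1}\omega_k\,\Prob[x_k\text{ is alive and not good}\mid T],\qquad B=\{v:Y_v>\eps^{1/8}\}.
\]
By Lemma \ref{lem:faults}, the terms with $k\le r$ or with $x_{k-r}$ irregular contribute at most $Cs(\ell/\eta)\log(\ell/s)\le\eps$ to $Y_v$. For the other terms use part 2 of Lemma \ref{lem:damping} and Markov's inequality. This gives
\[
\E Y_v\le C\eps^{1/4}+C\eps^{-3/4}s^2\sum_k\omega_k\sum_{j\le k+1}(P_j\zeta)(v).
\]
Each $P_j$ is doubly stochastic and $s^2\sum_kk\omega_k\le C$. By Markov's inequality and \eqref{eq:zeta}, we get $\Prob[v\in B]\le C\eps^{1/8}+\beta_v$ with $\sum_v\beta_v\le C\Delta\eps^{-6C_0-1}I\le\Delta I/s$.

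Let $v\in H\setminus B$. By \eqref{eq:CS} and Cauchy--Schwarz, the nodes that are not good have total weight at most $1+C\sqrt{Y_v}/s\le C\eps^{1/16}/s$, on average over the order. The expansion in Lemma \ref{lem:influence} holds for every order. Together with \eqref{eq:good}, this shows that
\[
\sum_{w\text{ not generic}}|\Psi_s(v,w)|\le\frac{C\eps^{1/16}}{s},
\qquad
\sum_w|\Psi_s(v,w)|\le\frac{1+C\eps^{1/16}}{s}\quad\text{if $v$ is generic.}
\]
The ratio of $\Psi_s(v,w)$ to $\Psi_s(w,v)$ is $m_w/m_v$. It is at most $C$ always, and at most $1+C\sqrt\eps$ if both vertices are generic.

Now split the sum $\sum_{v,w}|\Psi_s(v,w)\theta_v\theta_w|$ into three parts.
\begin{itemize}
\item Pairs that meet $B$ contribute at most $(2C_0/s)\|\theta\|\|\theta\one_B\|$, by Lemma \ref{lem:influence}.
\item Pairs of generic vertices outside $B$ contribute at most $(1+C\eps^{1/16})\|\theta\|^2/s$, by the Schur test.
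\item The remaining pairs form two blocks. In each block, one of the maximal row and column sums is at most $C\eps^{1/16}/s$ and the other is at most $C/s$. They contribute at most $C\eps^{1/32}\|\theta\|^2/s$.
\end{itemize}
The theorem follows with $s^\gamma=\eps^{1/64}$.
\end{proof}

A node is alive for $H$ exactly when it is alive for $G$ and none of its vertices lies in $N[T]$. In both proofs of part 2 of Lemma \ref{lem:damping}, we first fix the order and a walk $x_0,\dots,x_k$ that is alive for $G$. These are independent of the revealing process. We average over them at the end.

\subsection{Proof of Lemma \ref{lem:damping} for large degree}

Let $f_i$ be the fraction of the children of $x_i$ that are dead for $H$, and put $\Gamma(x_k)=\frac12\sum_{i=1}^{k-1}f_i$. Part 1 follows from \eqref{eq:step}.

For part 2, faults refer to $G$. Consider the triples $(i,y,w)$ with $1\le i<k$, where $y$ is a child of $x_i$ and $w$ is a child of $y$. Let $\mathcal P$ be the set of triples for which the steps to $y$ and to $w$ are not faulty and $\pi_{\ell_1}(w)\le\eps$. By Lemma \ref{lem:reroot} with $t=0$, every such $w$ is generic in $G$. By Markov's inequality,
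\begin{equation}\label{eq:P}
|\mathcal P|\ge d^2\Big(k-1-\frac2\eps\sum_{i<k}\pi(x_i)\Big).
\end{equation}

Each vertex $w$ ends at most $1+\eps d\le2\eps d$ triples of $\mathcal P$. To see this, note that these triples have distinct middle vertices, because the steps to $y$ are not faulty. For the triple with the largest $i$, a step from $w$ to any of the other middle vertices is faulty.

Let $Z$ be $1/d$ times the number of triples in $\mathcal P$ with $w\in T$. If $y$ has a neighbor in $T$, then $y$ is dead for $H$. So whenever $x_k$ is alive for $H$,
\begin{equation}\label{eq:GZ}
2\Gamma(x_k)\ge Z-\frac1d\sum_{i,y}(|N(y)\cap T|-1)_+ .
\end{equation}
Apply \eqref{eq:insert} first with $g=1$ and then with $g=\min\{1,s|S\cap N(y)|\}$. This gives
\[
\E|S\cap N(y)|\le C+2\tilde I_y,
\qquad
\E(|N(y)\cap T|-1)_+\le\sum_{w\sim y}s(2\lambda\E g+2I_w)\le C(s^2+s\tilde I_y).
\]

The compensator of $Z$ is $\tilde Z=\frac1d\sum_{\mathcal P}\int_0^sq_w(u)\,du$, and the jumps of $Z$ are at most $2\eps$. Hence
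\[
\E|Z-\tilde Z|\le\sqrt{2\eps\,\E Z}\le\sqrt\eps\,(1+\E Z),
\qquad
\E Z\le Cks+\frac{2s}d\sum_{i,y}\tilde I_y .
\]
By Lemma \ref{lem:rate},
\[
\E\Big(\frac{s|\mathcal P|}{d\Delta}-\tilde Z\Big)_+\le\frac{Cs}{d^2}\sum_{\mathcal P}\Big(\sqrt\eps+\frac{\zeta_w}{\sqrt\eps}\Big).
\]
By \eqref{eq:P}, Lemma \ref{lem:faults} and $1/d\le\eps$, the average shortfall of $s|\mathcal P|/(d\Delta)$ from $ks(d+1)/d$ is at most $C\eps(1+ks)$.

Insert these bounds into \eqref{eq:GZ} and average over the walk. The averages over $y$ and over $w$ become $P_{i+1}$ and $P_{i+2}$. Since $\tilde I\le\zeta$, part 2 follows. \qed

\subsection{Proof of Lemma \ref{lem:damping} for small degree}

Here $d\le\kappa^{-1/10}$. Call a non-root node $z$ \emph{marked} if there is a descending line $z=z_r,z_{r-1},\dots,z_0$ with these properties:
\begin{itemize}
\item $z_r,\dots,z_1$ are alive and $z_0$ is dead;
\item every other child of $z_r,\dots,z_1$ has a message within $\kappa^3$ of $1/d$.
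\end{itemize}
We call those other children the \emph{side children}.

\paragraph{The effect of one dead node.}
First suppose that $\lambda=\lambda_c$ and all side messages equal $1/d$. Put $\tau=-1/d$ and $a_j=1-\tau^j$. The message at $z_j$ is then $p^{(j)}=a_j/(da_{j+2})$. Indeed, this formula gives $p^{(0)}=0$ and $1-p^{(j)}=(d-1)a_{j+1}/(da_{j+2})$, so it satisfies the BP recursion
\[
\frac{p^{(j+1)}}{1-p^{(j+1)}}=\frac{d(1-p^{(j)})}{(d-1)^2}.
\]
Let $Z_j$ be the sum of $A(z_j,y)$ over the side children $y$ below $z_j$. Then $Z_0=0$ and
\[
Z_{j+1}=\sqrt{p^{(j+1)}}\left((d-1)/\sqrt d+\sqrt{p^{(j)}}\,Z_j\right).
\]
The numbers $X_j=a_{j+1}\sqrt{a_ja_{j+2}}\,Z_j$ satisfy $X_0=0$ and $X_{j+1}=X_j/d+(1-1/d)a_{j+1}a_{j+2}$. The solution is
\[
X_j=1-\tfrac12(1+\tau)^2\tau^j-Kd^{-j}+\tau^{2j+2},\qquad K=\frac{(d+1)^2}{2d^2}.
\]
Also $a_{j+1}\sqrt{a_ja_{j+2}}=1-\frac12(1+\tau)^2\tau^j+O(d^{-2j})$. Therefore $Z_r=1-K\kappa+O(\kappa^2)$.

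Now let $z$ be any marked node. Each partial derivative of $F_\lambda$ is at most $5/4$ in absolute value, and $(5/4)^r\le\kappa^{-1/3}$. So
\[
|p_{z_j}-p^{(j)}|\le Cd\kappa^{8/3}\qquad\text{for all }j\le r .
\]
This has two consequences. First, $p^{(j)}\ge1/(2d)$ for $j\ge1$, so each $A(z,y)$ changes by a factor $1+O(rd^2\kappa^{8/3})$. Hence
\begin{equation}\label{eq:marked}
\sum_{y\text{ side child}}A(z,y)\le1-K\kappa+C\kappa^2 .
\end{equation}
Second, none of $z_{r-1},\dots,z_1$ is marked. The line of such a node would pass through a side child of our line, at some height $j<r$ above its own dead end. That side child would have a message within $Cd\kappa^{8/3}$ of $p^{(j)}$. This is impossible, because $|p^{(j)}-1/d|\ge2\kappa/3$.

\paragraph{Part 1.}
Put $\rho=K\kappa-(C+1)\kappa^2$, with $C$ from \eqref{eq:marked}. Let $\Gamma(x_k)$ be $\rho$ times the number of marked nodes among $x_1,\dots,x_{k-r}$.

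For a non-root node $z$, let $U_j(z)$ be the sum of $A(z,x)e^{\chi j+\rho M}$ over the descendants $x$ that are $j$ levels below $z$. Here $M$ counts the marked nodes on the line from $z$ to $x$ that are at least $r$ levels above $x$. We show $U_j\le1$ by induction on $j$, starting from $U_0=1$.

If $j<r$ or $z$ is unmarked, use \eqref{eq:step}. Otherwise every descent of positive weight leaves the line of $z$ through a side child, and meets no further mark on that line. By \eqref{eq:marked} and $\chi r\le\kappa^2$,
\[
U_j(z)\le e^{\rho+\chi r}(1-K\kappa+C\kappa^2)\le1 .
\]
Part 1 is the case $z=x_1$, $j=k-1$.

\paragraph{A revealed vertex creates a mark.}
Let $x$ be a non-root node that is alive for $H$. Let $w\in T$ be the end of a descendant $r+1$ levels below $x$, and suppose that $x$ is regular in $H'=G-N[T-w]$. We claim that $x$ is marked.

Since $\eta<d^{-11r}$, no walk of $11r$ steps from $x$ has a faulty step for $H'$. So the line from $x$ to $w$, together with the children of $w$, forms a subtree $\Lambda$ of $H'$ that contains $N[w]$. In $H=H'-N[w]$ the parent $z_0$ of $w$ is dead, and the nodes above it are alive.

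Consider a walk from $x$ that enters a vertex of $\Lambda$ along an edge outside $\Lambda$. It can be continued inside $\Lambda$ back to the vertex $x$ in at most $r+2$ steps, and this produces a faulty step. So such an entry occurs within $\ell-r-2$ steps with probability at most $d^{r+2}\eta$.

A side child $y$ is visited with probability at least $\kappa$. Hence the walk from $y$ dies in $H$ within $\lceil\kappa^{-16}\rceil$ steps with probability at most $(1+d^{r+2})\eta/\kappa\le\kappa^8$. Lemma \ref{lem:fixed} gives $|p_y-1/d|\le C\kappa^4\le\kappa^3$, which proves the claim.

\paragraph{Part 2.}
Let $\mathcal J$ be the set of $i\in\{1,\dots,k-r\}$ for which $\pi(x_i)\le\eta/2$ in $G$. Let $\mathcal W$ be the set of nodes that lie $r+1$ levels below some $x_i$ with $i\in\mathcal J$. By Lemma \ref{lem:reroot}, their end vertices are generic in $G$.

These end vertices are distinct. Suppose that two different descents, from $x_i$ and from $x_j$ with $i\le j$, end at the same vertex. Follow the descent from $x_j$ until the two merge for the last time, and then follow the other one backward to $x_i$. This is a non-backtracking walk from the node $x_j$, of length at most $2r+2$, that repeats a vertex. This contradicts the regularity of $x_j$. We may thus regard $\mathcal W$ as a set of $d|\mathcal J|/\kappa$ vertices.

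Call $w\in\mathcal W\cap T$ \emph{spoiled} if the walk from the corresponding $x_i$ meets $N[T-w]$ within $\ell$ steps with probability more than $\eta/2$. Two given vertices both lie in $T$ with probability at most $s^2$. By Markov's inequality, the number $N_0$ of spoiled vertices satisfies
\[
\rho\,\E N_0\le\rho|\mathcal W|\cdot\frac{2}{\eta}\,s^2\ell(\Delta+1)\le\eps ks .
\]

Suppose $x_k$ is alive for $H$. By the claim, each unspoiled $w\in\mathcal W\cap T$ makes its $x_i$ marked. Different unspoiled vertices belong to different $i$, because $d^{-r-1}>\eta/2$. Therefore
\[
\Gamma(x_k)\ge\rho\,(|\mathcal W\cap T|-N_0).
\]

The compensator of $|\mathcal W\cap T|$ is $\tilde Z=\sum_{w\in\mathcal W}\int_0^sq_w(u)\,du$, and the difference has second moment at most $s|\mathcal W|$. So
\[
\rho\,\E\big||\mathcal W\cap T|-\tilde Z\big|\le C\sqrt{d\kappa ks}\le\eps(1+ks).
\]
By Lemma \ref{lem:rate},
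\[
\rho\,\E\Big(\frac{s|\mathcal W|}{\Delta}-\tilde Z\Big)_+\le\frac{Cs}{d^{r+1}}\sum_{w\in\mathcal W}\Big(\sqrt\eps+\frac{\zeta_w}{\sqrt\eps}\Big).
\]
Finally,
\[
\frac{\rho s|\mathcal W|}{\Delta}=(1-O(\kappa))\,|\mathcal J|\,s\,\frac{d+1}{2d},
\]
and by Lemma \ref{lem:faults} the average of $s(k-|\mathcal J|)$ is at most $\eps(1+ks)$. Add these errors and average over the walk. The average over the descendants of $x_i$ becomes $P_{i+r+1}$, and part 2 follows. \qed

\section{Lower Bound: Proof of Theorem \ref{thm:lower}}

Constants here may depend on $\Delta$. We use the theorem of Ju, Liu and Yin \cite{JLY} on spectral independence through criticality. It is stated there for the influence matrix. Since all the variances $\Var_\mu(\sigma_v)$ are bounded below, it gives the following for the covariance matrix.
\begin{itemize}
\item On every graph with at most $N$ vertices, and for $\lambda\in[\lambda_c/2,\lambda_c]$, its norm is at most $C\sqrt N$.
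\item For every $N>\Delta$, on some $N$-vertex graph its norm at $\lambda_c$ is at least $c\sqrt N$.
\end{itemize}

Let $N=\min\{n,\lfloor\delta^{-2}\rfloor\}$, with $N=n$ if $\delta=0$. Suppose first that $N>\Delta$. Take a graph as in the second item, and a unit vector $\theta$ such that $f=\langle\theta,\sigma\rangle$ has variance at least $c\sqrt N$. Run the revealing process with $\nu=\mu$ up to time $s=-\log(1-\delta)\le2/\sqrt N$. By the first item,
\[
-\frac{d}{du}\E\,\Var(f\mid\FF_u)=\E\sum_{w\in G_u}\frac{\Cov(f,\sigma_w\mid\FF_u)^2}{m_w(u)}\le C\sqrt N\,\E\,\Var(f\mid\FF_u).
\]
So on some induced subgraph $G'$, at fugacity $(1-\delta)\lambda_c$, the function $f$ has variance at least $c'\sqrt N$. When each vertex is updated at rate $1$, the Dirichlet form of $f$ is at most $1$. The spectral gap $g$ of that chain on $G'$ is therefore at most $\min\{1,C\delta_*\}$. If $N\le\Delta$, then $\delta_*$ is bounded below, and a single vertex serves as $G'$.

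Let $G$ consist of $L=\lfloor n/N\rfloor\ge c\delta_*^2n$ copies of $G'$, padded with isolated vertices. The relaxation time on $G$ is at least $n/g$, so $\Tmix\ge cn/g$ by \cite[Chapter 12]{LP}. This suffices when $L$ is bounded.

For large $L$, take an eigenfunction $\varphi$ of $G'$ for the gap $g$, scaled so that $\max|\varphi|=\varphi(S_0)=1$. Start every copy at $S_0$, and let $\Phi$ be the sum of $\varphi$ over the copies. After $t$ steps, $\Phi$ has mean $L(1-g/n)^t$. The product of $\varphi$ over two copies is an eigenfunction with eigenvalue $1-2g/n\le(1-g/n)^2$. So the summands have nonpositive covariances, and $\Var\,\Phi\le L$.

At stationarity $\Phi$ has mean $0$ and variance at most $L$. By Chebyshev's inequality, the distance from stationarity exceeds $1/4$ as long as $(1-g/n)^t\ge8/\sqrt L$. Hence $\Tmix\ge c(n/g)\log L$. \qed

\end{document}
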